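\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Waves on hyperbolic surfaces beyond the Ehrenfest time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent In 1979 Berry and Balazs \cite{BB} pointed out that a semiclassical wave follows its classical wavefront in phase space only until neighbouring folds of the front come close enough to interfere. In a chaotic system this takes only logarithmically long. We are concerned with what happens afterwards.

Let $M$ be a connected oriented hyperbolic surface of finite area, let $\Delta\ge 0$ be its Laplacian, and put $U(t)=e^{-ith\Delta/2}$. By a \emph{WKB state} we mean a function
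$$
\psi=a\,e^{iS/h},\qquad a\in C_c^\infty(\Omega),\quad |\nabla S|=1,\quad \kappa:=\operatorname{div}\nabla S>-1,
$$
where $S$ is real and smooth on an open set $\Omega\subset M$. The condition on the curvature $\kappa$ of the wavefronts says that the rays never focus and eventually diverge. Outgoing spherical waves are examples. So are \emph{plane waves}, for which $\Omega$ is identified isometrically with an open subset of the upper half-plane and $S=-\log y$.

Schubert \cite{S1} showed, for general Anosov flows, that such states become equidistributed in phase space. His proof uses Egorov's theorem and works for $t$ up to a multiple of the Ehrenfest time, which here is
$$
t_E=\log(1/h).
$$
Arguments that compare the quantum and classical evolutions must stop at $t_E$. At time $t$ about $e^t$ sheets of the wavefront pass through a point, with directions about $e^{-t}$ apart, and sheets whose directions agree to within $h$ are not orthogonal. For $t>t_E$ the interference terms outnumber the classical ones.

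The importance of getting past this time is stressed in \cite{S2}; see \cite{TH} for numerical experiments. It is shown in \cite{S2} that the sum over sheets continues to approximate a plane wave long after $t_E$, but this does not say where the mass of that sum lies. Apart from the arithmetic case of Eisenstein series, where $L$-functions are available \cite{LS}, we know of no result giving equidistribution of an individual wave beyond $t_E$ on a fixed hyperbolic surface. We prove such a result on every surface.

Let $\mu$ be the Liouville probability measure on the unit tangent bundle $Y$ of $M$, viewed as a subset of $T^*M$. An observable is either a function $A\in C_c^\infty(T^*M)$, with a semiclassical quantization $\Op(A)$ whose kernel is compactly supported (see \cite{Z}), or a function $A\in C_c^\infty(M)$ acting by multiplication.

\begin{thm}\label{main}
Let $\psi$ be a WKB state, $A$ an observable and $\eps>0$. For all $t\ge0$ and $0<h\le 1$ we have
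$$
\langle \Op(A)U(t)\psi,U(t)\psi\rangle=\|\psi\|^2\int_Y A\,d\mu+O\big(e^{-ct}+h^{5/6-\eps}e^{2t/3}\big),
$$
where $c=c(M)>0$. In particular $U(t)\psi$ equidistributes whenever $t\to\infty$ with $t\le(\frac54-\eps)t_E$. For $A$ supported in a fixed compact set the implied constant is $O(\|A\|_{C^k})$, with $k=k(\eps)$.
\end{thm}

Interference after the Ehrenfest time is a real obstacle. Quantized hyperbolic automorphisms of the torus have, along a sequence of values of $h$, a period of about twice their Ehrenfest time \cite{BD}, so that every state which has spread out reassembles. These revivals produce the scarred eigenfunctions of Faure, Nonnenmacher and De Bi\`evre \cite{FND}. On a hyperbolic surface no plane wave revives so soon.

\begin{thm}\label{revival}
Let $M$ be compact, let $\psi$ be a plane wave and let $\eps>0$. There is $c>0$ such that, for small $h$,
$$
\langle U(t)\psi,\psi\rangle\ll e^{-ct}\qquad\text{for } 0\le t\le(\tfrac94-\eps)t_E .
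$$
\end{thm}

On a compact surface equidistribution presumably lasts far longer than we can prove, and we do not claim that $\frac54$ is optimal. On the other hand, in the generality of Theorem \ref{main} it cannot be replaced by any number larger than $2$, as we show in Section 5.

The closest precedent for our method is the work of Flaminio, Forni and Tanis \cite{FFT} on horocycle integrals twisted by a character, for which a power saving was obtained earlier by Venkatesh \cite{V}. From \cite{FFT} we take the idea of comparing such an integral with an average over a thin neighbourhood and then counting close returns; our saving of $h^{1/6}$ at $t=t_E$ corresponds to theirs. Here there are many integrals, with varying frequencies, and we gain by treating them together. The plan of linearizing on short intervals and counting coincidences among the frequencies is that of Bombieri and Iwaniec \cite{BI}.

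\section{Proof of Theorem \ref{main}}

\noindent Put $X=e^t$, take $\eps$ small, and normalize $\|A\|_{C^k}\le1$. The left side in the theorem is bounded, so we may suppose that $h$ is small and that
\begin{equation}\label{range}
X^{2/3}h^{5/6-\eps}\le1 .
\end{equation}
Fix compact sets $K_0=\operatorname{supp}a$, $K_1$ and $K_2$ in $\Omega$, each in the interior of the next.

Let $g_t$ be the geodesic flow, put $v(z)=g_t(z,\nabla S(z))$, and let $\Phi_t(z)\in M$ be the base point of $v(z)$. We write $\perp$ for rotation by $\pi/2$. By the Jacobi equation, $d\Phi_t$ sends $\nabla S$ to $v$ and $(\nabla S)^\perp$ to $J_tv^\perp$, where
$$
J_t=\cosh t+\kappa\sinh t\asymp X\qquad\text{on }K_2 .
$$
Thus $\Phi_t$ is a local diffeomorphism. We call the points of $\Phi_t^{-1}(x)$, and the local inverses $z(x)$ through them, the \emph{sheets} over $x$. On a sheet, $S(z(x))$ has gradient $v$, and
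\begin{equation}\label{frame}
\nabla_vv=0,\qquad \nabla_{v^\perp}v=\kappa_tv^\perp,\qquad
\kappa_t=\frac{\partial_tJ_t}{J_t}=1+\frac{\kappa-1}{XJ_t}.
\end{equation}
The functions $X/J_t$ and $X^2(\kappa_t-1)$ have all derivatives bounded on $K_2$, uniformly in $t$. Hence the maps $z(x)$ also have uniformly bounded derivatives. Over a compact part of $M$, the sheets through $K_0$ extend to discs of a fixed radius without leaving $K_1$.

\begin{lemma}\label{spacing}
If $z\ne z'$ lie in $K_2$ and $\Phi_t(z)=\Phi_t(z')$, then the angle between $v(z)$ and $v(z')$ is $\gg1/X$. Consequently at most $O(1+X\alpha)$ sheets in $K_2$ over a given point have their directions in a given arc of length $\alpha$.
\end{lemma}

\begin{proof}
Suppose that the angle is at most $c_0/X$. Rotate $v(z)$ to $v(z')$ at unit speed, say counterclockwise, and apply $g_{-t}$. This gives a path of length $O(c_0)$ from $(z,\nabla S)$ to $(z',\nabla S)$. Along it the base point moves in the perpendicular direction with velocity $-\sinh t$, and the vector turns at the rate $\cosh t$. The angle from $\nabla S$ to the moving vector therefore has derivative
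$$
\cosh t+\kappa(z)\sinh t+O(c_0X),
$$
which is positive if $c_0$ is small. This angle vanishes at both ends, so the path is trivial and $z=z'$.
\end{proof}

The WKB approximation to $U(t)\psi$ is
$$
\psi_t(x)=e^{it/2h}\sum_{\Phi_t(z)=x}J_t(z)^{-1/2}a(z)e^{iS(z)/h}.
$$
Each term satisfies the eikonal and transport equations. Applying $ih\partial_t-\frac12h^2\Delta$ to it leaves only the Laplacian of the amplitude, which contributes $O(h^2X^{-1/2})$. There are $O(X)$ terms, so Duhamel's formula gives $\|U(t)\psi-\psi_t\|\ll hX^{1/2}$. After a fixed partition of unity on $M$, stationary phase shows that $\Op(A)$ multiplies each term by $A(v(z))$, with an error $O(hX^{-1/2})$. Hence, up to $O(hX^{1/2})$, the left side in the theorem equals
\begin{equation}\label{pairs}
\frac1X\int_M\ \sum_{z_0,z_1\in\Phi_t^{-1}(x)}w(z_0,z_1)A(v(z_0))\,e^{i(S(z_0)-S(z_1))/h}\,dx .
\end{equation}
Here $w=X(J_t(z_0)J_t(z_1))^{-1/2}a(z_0)\overline{a(z_1)}$ is supported in $K_0\times K_0$ and has bounded derivatives.

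The terms $z_0=z_1$ contribute
\begin{equation}\label{diag}
\int_\Omega|a(z)|^2A(g_t(z,\nabla S))\,dz=\|\psi\|^2\int_YA\,d\mu+O(e^{-ct}).
\end{equation}
This is the usual consequence of mixing. Since $\kappa\ne-1$, the graph of $\nabla S$ is transverse to the stable horocycles, and thickening it along them to width $r$ changes the integral by $O(r)$. Exponential mixing of the geodesic flow \cite{R} evaluates the thickened integral with an error $O(r^{-C}e^{-c't})$. We take $r$ to be a small power of $e^{-t}$.

Now let $z_0\ne z_1$, and let $\theta$, with $|\theta|\le\pi$, be the angle from $v(z_0)$ to $v(z_1)$. Let $\partial_1$ and $\partial_2$ denote differentiation in $x$ along $v(z_0)$ and $v(z_0)^\perp$. From \eqref{frame},
\begin{equation}\label{angle}
\partial_1\theta=-\kappa_t(z_1)\sin\theta,\qquad
\partial_2\theta=\kappa_t(z_1)\cos\theta-\kappa_t(z_0).
\end{equation}
As $|\theta|\gg1/X$, all derivatives of $\theta$ are $O(|\theta|)$. In the same frame the gradient of $S(z_0)-S(z_1)$ is $(1-\cos\theta,-\sin\theta)$, which has length $\asymp|\theta|$.

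Put $\beta=h^{1-\eps}$, and fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. In the part of \eqref{pairs} weighted by $1-\chi(\theta/\beta)$, every integration by parts gains a factor $h/|\theta|\le h^\eps$. That part is therefore $O(h)$. What remains is the interference between nearly parallel sheets. Its trivial bound is $X\beta$, which is useless once $t\ge t_E$. In the next section we prove the following.

\begin{prop}\label{mainprop}
Assume \eqref{range}, and let $I$ be the part of \eqref{pairs} with $z_0\ne z_1$, weighted by $\chi(\theta/\beta)$. Then $I\ll X^{2/3}h^{5/6-\eps}$.
\end{prop}

Since $hX^{1/2}\le h^{5/6}X^{2/3}$, Theorem \ref{main} follows from \eqref{diag} and Proposition \ref{mainprop}.

\section{Proof of Proposition \ref{mainprop}: Nearly parallel sheets}

\noindent By Lemma \ref{spacing} we have $I=0$ unless $X\beta\gg1$, which we now assume. Set
$$
H=(hX^2)^{1/3},\qquad \eta=h^\eps H^{-2},\qquad\delta=2h/H .
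$$
Then $H\to\infty$ as $h\to0$, while \eqref{range} says that $H\le h^{-1/2+\eps}$. It follows that
\begin{equation}\label{param}
(H\beta)^2\le h,\qquad\beta\le\eta=o(1),\qquad\delta X=o(1),\qquad X^2\delta\eta=2h^\eps .
\end{equation}

Let $\Omega_n$ be the set of $(z_0,\dots,z_n)\in\Omega^{n+1}$ whose entries have a common image $x$ under $\Phi_t$. It is locally diffeomorphic to $M$, and we give it the measure $dx$. Let $\theta_j$ be the angle from $v(z_0)$ to $v(z_j)$. We define a local flow on $\Omega_n$ by moving $x$ with velocity $v(z_0)^\perp$, that is, along the wavefront of the first sheet. By \eqref{frame} this vector field has divergence zero, so the flow preserves measure. If $s$ is the time of the flow, then \eqref{frame} and \eqref{angle} give
\begin{equation}\label{ode}
\begin{split}
\frac{dz_j}{ds}&=\sin\theta_j\,\nabla S+\frac{\cos\theta_j}{J_t}(\nabla S)^\perp,\\
\frac{d\theta_j}{ds}&=\cos\theta_j-1+O(X^{-2}).
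\end{split}
\end{equation}
The error term is $X^{-2}$ times a function of $(z_0,z_j,\theta_j)$ with bounded derivatives. For $z_j\neq z_0$ we have $|\theta_j|\gg 1/X$. By induction, the $l$-th derivatives in $s$ of $z_j$ and $\theta_j$ are then $O(|\theta_j|^l)$ and $O(|\theta_j|^{l+1})$.

In particular we have the following persistence property. Suppose that at $s=0$ the points lie in $K_i$, with $i=0$ or $1$, and that all the angles are $O(m)$, where $1/X\ll m=o(1)$. Then for $|s|\le c_1/m$ the points remain in $K_{i+1}$, and each nonzero angle keeps its sign and changes by a factor of at most $2$. Here $c_1>0$ is a small constant.

Write $Y=\Gamma\backslash\mathrm{PSL}_2(\R)$, with the identity corresponding to the downward unit vector at $i$, and put
$$
n_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
R_\vartheta=\begin{pmatrix}\cos\frac\vartheta2&\sin\frac\vartheta2\\-\sin\frac\vartheta2&\cos\frac\vartheta2\end{pmatrix}.
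$$
Then $yn_s$ moves along a wavefront of curvature $1$, and $yR_\vartheta$ is the vector $y$ rotated by $\vartheta$. Let $Y_1$ be a compact set containing the support of $A|_Y$, and let $Y_2$ be a compact neighbourhood of $Y_1$. For $i=1,2$ define
$$
F_i(y,\xi)=\sup_B\Big|\frac1H\int B(yn_s,s/H)\,e^{\mathrm i\xi s}\,ds\Big|,
$$
where $B$ runs over smooth functions supported in $Y_i\times[-i,i]$ with $\|B\|_{C^5}\le1$.

\begin{lemma}\label{maximal}
(i). For every $y\in Y$ we have $\int_\R F_2(y,\xi)^2d\xi\ll1/H$.

\noindent (ii). If $|\xi|\le4h^{-\eps}$, $|\vartheta|\le\eta$ and $|\omega|\le1/H$, then
$$
F_1(y,\xi)\ll F_2(yR_\vartheta,\xi+\omega).
$$
\end{lemma}

\begin{proof}
Using a partition of unity and Fourier series in four variables, we may write $B=\sum_jb_jB_j$. The $B_j$ are fixed functions, bounded by $1$ and supported in $Y\times[-3,3]$, and $|b_j|\le w_j$ for a fixed summable sequence $w_j$. Thus $F_2(y,\xi)$ is at most
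$$
\sum_jw_j\Big|\frac1H\int B_j(yn_s,s/H)e^{i\xi s}ds\Big| .
$$
By Plancherel's theorem each absolute value has norm $O(H^{-1/2})$ in $L^2(d\xi)$. This proves (i).

For (ii), put $y'=yR_\vartheta$, $D=\sin\frac\vartheta2$ and $d=\cos\frac\vartheta2+Ds$. Multiplying matrices, we find that
$$
yn_s=y'n_{s'}b,\qquad s'=s-\frac{D(1+s^2)}d,\qquad b=\begin{pmatrix}1/d&0\\D&d\end{pmatrix}.
$$
For $|s|\le H$ the matrix $b$ is within $o(1)$ of the identity, $s'=s+o(1)$ and $ds'/ds=1+o(1)$. Since $|\xi|\eta H^2\ll1$, the quantities $s/H$, $b$ and $\xi s-(\xi+\omega)s'$ have bounded derivatives of all orders as functions of $s'/H$. Changing the variable from $s$ to $s'$ therefore turns any integral in the definition of $F_1(y,\xi)$ into a bounded multiple of one in the definition of $F_2(y',\xi+\omega)$.
\end{proof}

We first bound $I$ in terms of $F_1$. Regard $I$ as an integral over $\Omega_1$, and fix $W\in C_c^\infty(-1,1)$ with integral $1$. Since the flow preserves measure, we may replace the integrand by its average along the flow with weight $H^{-1}W(s/H)$. By persistence, this average vanishes unless the initial pair satisfies
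\begin{equation}\label{star}
z_0,z_1\in K_1,\qquad0<|\theta_1|\le4\beta .
\end{equation}

Along the flow $S(z_0)$ is constant and $S(z_1)$ has derivative $\sin\theta_1$. By \eqref{ode} and the inequality $(H\beta)^2\le h$, the phase $(S(z_0)-S(z_1))/h$ equals $-s\theta_1(0)/h$, plus a constant, plus a function of $s/H$ with bounded derivatives. The weight $w\chi(\theta_1/\beta)$ also has bounded derivatives in $s/H$.

The curve $y(s)=v(z_0(s))$ is very nearly a horocycle. Its logarithmic derivative differs from that of $n_s$ by $\kappa_t-1=O(X^{-2})$ times the generator of rotations. For $|s|\le H$ the path $u\mapsto y(u)n_{s-u}$, with $u$ between $0$ and $s$, therefore has speed $O(H^2X^{-2})$. So $y(s)$ is within $O(H^3X^{-2})=O(h)$ of $y(0)n_s$. There are $O(X^2\beta)$ pairs \eqref{star} over each point, and we obtain
\begin{equation}\label{step1}
I\ll\frac1X\int_M{\sum}^*F_1\big(v(z_0),-\theta_1/h\big)\,dx+hX\beta,
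\end{equation}
where $\sum^*$ runs over these pairs.

Fix $x$, and let $Y_x$ be the circle of unit vectors at $x$. To each pair attach the rectangle in $Y_x\times\R$ with centre $(v(z_0),-\theta_1/h)$ and sides $2\eta$ and $2/H$. Let $N(y,\xi)$ be the number of rectangles containing $(y,\xi)$. The rectangles of $(z_0,z_1)$ and $(z_2,z_3)$ can meet only if
\begin{equation}\label{quad}
0<|\theta_1|\le4\beta,\qquad|\theta_2|\le2\eta,\qquad|\theta_3-\theta_2-\theta_1|\le\delta .
\end{equation}
Let $\mathcal E(x)$ be the number of quadruples of sheets in $K_1$ over $x$ satisfying \eqref{quad}. Then $\iint N^2\ll\mathcal E(x)\eta/H$. Lemma \ref{maximal} and the Cauchy--Schwarz inequality give
\begin{equation}\label{step2}
{\sum}^*F_1\big(v(z_0),-\theta_1/h\big)\ll\frac H\eta\iint_{Y_x\times\R}F_2N\ll\eta^{-1/2}\mathcal E(x)^{1/2}.
\end{equation}

At a particular point the directions of the sheets might form an arithmetic progression, and then $\mathcal E(x)$ would be large. The next lemma shows that the nonlinearity of \eqref{ode} quickly destroys such coincidences.

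\begin{lemma}\label{energy}
We have $\int_M\mathcal E(x)\,dx\ll X^2\beta$.
\end{lemma}

\begin{proof}
Let $C$ be a large constant. By Lemma \ref{spacing}, over each point there are $O(X^2\beta)$ quadruples with $|\theta_2|\le C/X$: there are $O(X)$ choices for $z_0$, then $O(X\beta)$ for $z_1$, and $O(1)$ for each of $z_2$ and $z_3$.

Divide the other quadruples into sets $\mathcal A\subset\Omega_3$ on which $P<|\theta_1|\le2P$ and $Q<|\theta_2|\le2Q$. Here $P$ and $Q$ run over dyadic values with $1/X\ll P\ll\beta$ and $C/X\le Q\ll\eta$. Put $m=\max(P,Q)$ and $\ell=c_1/(2m)$, and follow a point of $\mathcal A$ for $|s|\le2\ell$. By persistence $\theta_1$ and $\theta_2$ keep their signs and sizes. By \eqref{ode},
$$
\frac d{ds}(\theta_3-\theta_2)\ll m|\theta_3-\theta_2|+X^{-2},
$$
so that $\theta_3-\theta_2$ remains $O(P)$. Let $\mathcal B$ be the set swept out by $\mathcal A$ for $|s|\le\ell$. Lemma \ref{spacing} shows that its measure satisfies
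$$
|\mathcal B|\ll X\cdot XP\cdot XQ\cdot XP=X^4P^2Q .
$$

Now put $f=\theta_3-\theta_2-\theta_1$. Wherever $|f|\le\delta$ on such an orbit, \eqref{ode} gives
\begin{align*}
\frac{df}{ds}&=\cos(\theta_1+\theta_2+f)-\cos\theta_1-\cos\theta_2+1+O(X^{-2})\\
&=(1-\cos\theta_1)(1-\cos\theta_2)-\sin\theta_1\sin\theta_2+O(m\delta+X^{-2}).
\end{align*}
The first term is $o(PQ)$. So is $m\delta$, because $\delta=o(1/X)$. Also $X^{-2}\ll PQ/C$. If $C$ is large enough, it follows that $df/ds$ has a fixed sign and size $\gg PQ$ wherever $|f|\le\delta$. The orbit can thus cross the band $|f|\le\delta$ only once, and it spends a time $O(\delta/(PQ))$ there.

Since the flow preserves measure, integrating over $\mathcal B$ the time spent in $\mathcal A$ gives $2\ell|\mathcal A|\ll|\mathcal B|\delta/(PQ)$. That is, $|\mathcal A|\ll\delta X^4Pm$. Summing over $P$ and $Q$ and using \eqref{param}, we get a total of
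$$
O(\delta X^4\beta\eta\log X)=O(X^2\beta h^\eps\log X)=O(X^2\beta). \qedhere
$$
\end{proof}

Insert \eqref{step2} into \eqref{step1}, and apply the Cauchy--Schwarz inequality and Lemma \ref{energy}. As $M$ has finite area, we conclude that
$$
I\ll(\beta/\eta)^{1/2}+hX\beta=X^{2/3}h^{5/6-\eps}+Xh^{2-\eps}.
$$
By \eqref{range} the first term dominates, and the Proposition follows.

\section{Proof of Theorem \ref{revival}}

\noindent We combine Theorem \ref{main} with the fact that a plane wave run backwards stays close to a single geodesic for almost a whole Ehrenfest time.

\begin{lemma}\label{back}
Let $M$ be compact, let $\psi$ be a plane wave, and let $0<\gamma<1$. For small $h$ and $0\le\tau\le(1-\gamma)t_E$ there is a geodesic segment of bounded length such that, outside its $O(e^{-\gamma\tau/4})$-neighbourhood, $U(-\tau)\psi$ has $L^2$ norm $O(e^{-\gamma\tau/2})$.
\end{lemma}

\begin{proof}
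Write points of the upper half-plane as $x+ie^{-\rho}$, and functions as $e^{-\rho/2}g(x,\rho)$. The norm becomes that of $L^2(dx\,d\rho)$, and $\Delta$ becomes $-\partial_\rho^2-e^{-2\rho}\partial_x^2+\frac14$. The state $\psi$ is the sum of the $\Gamma$-translates of the function corresponding to $b(x,\rho)e^{i\rho/h}$, for some $b\in C_c^\infty$. Let $\hat b(\nu,\rho)$ be the Fourier transform of $b$ in $x$.

Put $\Lambda=e^{\gamma\tau/2}$. Then $h\Lambda e^\tau$ is $o(1)$, and is at most $1/\Lambda$. For $|\nu|\le2\Lambda$ and $\rho\ge-\tau-O(1)$ we may therefore define
$$
p=(1-h^2\nu^2e^{-2\rho})^{1/2},\qquad\Theta=\int_0^\rho p\,d\rho,\qquad T=\int_0^\rho\frac{d\rho}p=\rho+O(1).
$$
For $-\tau\le t\le0$ define $G_t$ by
$$
\widehat G_t(\nu,\rho)=\chi(\nu/\Lambda)\,p^{-1/2}\,\hat b(\nu,T-t)\,e^{i(\Theta-t/2)/h-ith/8}.
$$
This is supported in $\rho=t+O(1)$. It satisfies the eikonal and transport equations, so $h^{-2}(ih\partial_t-\frac12h^2\Delta)G_t$ has the same form, with the amplitude replaced by half its second derivative in $\rho$.

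Each derivative in $\nu$ costs a factor $O(1+h\Lambda e^{2|t|})$. By Plancherel's theorem,
\begin{equation}\label{weights}
\|(xe^{t})^lG_t\|\ll(e^{-|t|}+h\Lambda e^{|t|})^l\ll1\qquad(l=0,1,2),
\end{equation}
and the same holds for $h^{-2}(ih\partial_t-\frac12h^2\Delta)G_t$. For bounded $\rho$ we have $\Theta=\rho+O(h^2\nu^2)$, and so in the same way $\|(1+x^2)(G_0-be^{i\rho/h})\|\ll h+1/\Lambda$.

Cut the strip $\rho=t+O(1)$ into the pieces $|xe^t-n|\le\frac12$ with $n\in\mathbb Z$. These have bounded diameter, so summation over $\Gamma$ is a uniformly bounded map from $L^2$ of each piece to $L^2(M)$. The weights in \eqref{weights} make the sum over $n$ converge. By Duhamel's formula, $U(-\tau)\psi$ differs from the sum of the $\Gamma$-translates of $e^{-\rho/2}G_{-\tau}$ by $O(h(1+\tau)+1/\Lambda)=O(1/\Lambda)$. By \eqref{weights} with $l=2$, the region $|xe^{-\tau}|\ge\Lambda^{-1/2}$ contributes $O(1/\Lambda)$. The rest of the strip lies within $O(\Lambda^{-1/2})$ of a bounded segment of the geodesic $x=0$.
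\end{proof}

To prove the theorem put $\gamma=4\eps/9$, $t_1=5t/9$ and $\tau=4t/9$. Then $t_1\le\frac54(1-\gamma)t_E$ and $\tau\le(1-\gamma)t_E$, and
$$
\langle U(t)\psi,\psi\rangle=\langle U(t_1)\psi,U(-\tau)\psi\rangle .
$$
For $e^{-\gamma\tau/4}\le r\le1$ choose $B\in C^\infty(M)$ with $0\le B\le1$, equal to $1$ on the neighbourhood in Lemma \ref{back}, supported in a set of area $O(r)$, and with $\|B^2\|_{C^k}\ll r^{-k}$. The Lemma gives
$$
\langle U(t)\psi,\psi\rangle\ll\|BU(t_1)\psi\|+e^{-\gamma\tau/2}.
$$
Theorem \ref{main}, applied to $B^2$ with $\gamma/3$ in place of $\eps$, gives
$$
\|BU(t_1)\psi\|^2\ll r+r^{-k}(e^{-ct_1}+h^{\gamma/2}).
$$
Since $h\le e^{-4t/9}$, taking $r$ to be a small power of $e^{-t}$ completes the proof.

\section{Discussion}

\noindent Theorem \ref{revival} limits the mechanism of \cite{FND} quantitatively. Let $M$ and $\psi$ be as in that theorem, put $L=(\frac94-\eps)t_E$, and let $\Pi$ be the projection onto the eigenspace of $h\Delta/2$ with eigenvalue $\lambda$. For $\tau\le L$ set
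$$
\Psi_\tau=\int_0^\tau e^{-i\lambda t}U(-t)\psi\,dt .
$$
By Theorem \ref{revival} we have $\|\Psi_\tau\|^2=\tau D+O(1)$, where $D$ is the integral of $e^{i\lambda t}\langle U(t)\psi,\psi\rangle$ over $[-L,L]$. Since $\Pi\Psi_\tau=(\tau/L)\Pi\Psi_L$, it follows that
$$
\|\Pi\Psi_\tau\|^2\le\frac\tau L\|\Psi_\tau\|^2+O(1).
$$
This amounts to majorizing the indicator function of $\{\lambda\}$ by a Fej\'er kernel whose Fourier transform is supported in $[-L,L]$. When one of the rays is a closed geodesic, $\Psi_{t_E}$ is the analogue of the localized quasimode of \cite{FND}. On the torus half of its mass can lie in one eigenspace. Here the proportion is at most $\frac49+o(1)$, provided $\|\Psi_{t_E}\|\to\infty$. This does not by itself bound the mass that an eigenfunction places on a closed geodesic.

The number $\frac54$ is where our treatment of \eqref{step1} ends. We take absolute values over about $Xh$ companions of each sheet and save $H^{1/2}$ on each, while the phases are linear only for $H\le h^{-1/2}$.

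Finally we show that equidistribution can fail after time $2t_E$. The reason is the time delay in scattering on a modular surface, studied by Gutzwiller \cite{G}. We work on $\mathrm{PSL}_2(\mathbb Z)\backslash\mathbb H$; the example lifts to any torsion-free finite cover. Take $\psi=a(y)y^{-i/h}$ with $0\neq a\in C_c^\infty(2,3)$. Apart from a constant of size $O(h)$, this equals $\int f(r-1/h)E(z,\frac12-ir)\,dr$, where $f$ is a fixed Schwartz function and $E$ is the Eisenstein series. The constant term of $E(z,\frac12-ir)$ is (see \cite{I})
$$
y^{\frac12-ir}+\frac{\zeta^*(1+2ir)}{\zeta^*(1-2ir)}\,y^{\frac12+ir},\qquad\zeta^*(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s).
$$
The quotient has modulus $1$. By Stirling's formula and the bound $(\zeta'/\zeta)(1+ir)\ll\log r/\log\log r$ (Theorem 5.17 of \cite{T}), its argument has derivative $(2+o(1))\log r$.

Accordingly, up to $O(h)$, the constant term of $U(t)\psi$ is $y^{1/2}$ times $g_-(u)+g_+(u)$, where $u=\log y$. For $t\ll t_E$ Plancherel's theorem gives, in $L^2(du)$,
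$$
\|g_+\|=\|\psi\|,\qquad\|(u-t+2t_E)g_+\|=o(t_E),\qquad\|(u+t)g_-\|\ll1 .
$$
At $t=(2+\eps)t_E$, all but $o(1)$ of the mass of $U(t)\psi$ therefore lies in the region $y>h^{-\eps/2}$. Thus the largest constant that can replace $\frac54$ in Theorem \ref{main}, for all surfaces of finite area, lies between $\frac54$ and $2$. We have not determined it.

\end{document}
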